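# A converse to De Giorgi's theorem for fractional and classical gradients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homogeneous elliptic operators $\mathcal D$, of integer or fractional order $s$ and with even or odd analytic symbol, for which solutions of $\mathcal D^*(A\mathcal Du)=0$ are Hölder continuous whenever $A$ is bounded, measurable and elliptic. This happens exactly when $s\ge\kappa$, where $\kappa$ depends only on the range of the symbol and takes only three values. It is $0$ if the range is constant, $1$ if the range or its orthogonal complement is that of the gradient up to a constant summand, and $d/2$ in every other case. In the last case, no fixed gain of integrability over Sobolev's embedding is possible.

## 1 Introduction

In [17, 18], Shieh and Spector developed a theory of partial differential equations based on the Riesz fractional gradient $D^s$, the Fourier multiplier $i\xi|\xi|^{s-1}$. They asked whether the theorem of De Giorgi and Nash [5, 16] holds in this theory [18, Open Problem 1.7]. Since De Giorgi's proof rests on truncation, they also asked whether the associated energies are Dirichlet forms, or are given by positive kernels.

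The kernel representation fails even for constant coefficients [7]. Moreover, the equation for $D^s$ is a classical equation for the Riesz potential $I_{1-s}u$, and Meyers' example [14] has been carried over to it in [2, Section 5]. A negative answer for $D^s$ itself requires no further idea, and we claim no novelty for that case. A more basic question remains: *for which gradients, fractional or not, is De Giorgi's theorem true?* The purpose of this paper is to answer it.

Let $d\ge2$ and $s>0$. We call a Fourier multiplier $\mathcal D$ *admissible of order $s$* if its symbol $\mathcal D(\xi)$ is an $M\times N$ matrix which is injective, real analytic and homogeneous of degree $s$ on $\mathbb R^d\setminus\{0\}$, and is either real and even, or imaginary and odd. This includes $D^s$, its anisotropic variants with analytic odd kernels, and every homogeneous differential operator with real constant coefficients and injective symbol.

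We consider $u\in H^s(\mathbb R^d;\mathbb R^N)$ such that

$$\int_{\mathbb R^d}A(x)\mathcal Du\cdot\mathcal D\varphi\,dx=\int_{\mathbb R^d}G\cdot\mathcal D\varphi\,dx\qquad\text{for all }\varphi\in C_c^\infty(\Omega;\mathbb R^N).\tag{1}$$

Here $\Omega$ is open and $A:\mathbb R^d\to\mathbb R^{M\times M}$ is *elliptic*, meaning that it is measurable, $|A|\le\Lambda$ and $Av\cdot v\ge\Lambda^{-1}|v|^2$ for some $\Lambda$.

### 1.1 The classification

By a *bundle* we mean a family of subspaces $V(\xi)\subset\mathbb R^M$, $\xi\ne0$, whose orthogonal projections $P(\xi)$ are real analytic and satisfy $P(t\xi)=P(\xi)$ for all real $t\neq0$. The bundle of $\mathcal D$ is the range of the real matrix $\mathcal D(\xi)$ or $i\mathcal D(\xi)$. We say that $V$ is *of gradient type* if

$$V(\xi)=V_0\oplus\mathbb R\,J\xi$$

for a fixed subspace $V_0$ and an injective linear map $J:\mathbb R^d\to V_0^\perp$. Define

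$$\kappa=\begin{cases}0&\text{if $V$ is constant,}\\ 1&\text{if $V$ or $V^\perp$ is of gradient type,}\\ d/2&\text{otherwise.}\end{cases}$$

In the third case we call $V$ *generic*.

**Theorem 1.1.** *For an admissible operator $\mathcal D$ of order $s$, the following are equivalent.*

1. *For every elliptic $A$ and every $G\in L^2\cap L^p$ with $p>d/s$, all solutions of (1) are locally Hölder continuous in $\Omega$.*
2. *For every symmetric elliptic $A$, all solutions of (1) with $G=0$ are locally bounded in $\Omega$.*
3. *$s\ge\kappa$.*

*If $s<\kappa$, then for each $q>d/(\kappa-s)$ there are a ball $\Omega$, a symmetric elliptic $A$ and a solution of (1) with $G=0$ which is not in $L^q_{loc}(\Omega)$.*

Thus, below order one, only operators with constant range satisfy De Giorgi's theorem. For $1\le s<d/2$, the only further cases are those which reduce to De Giorgi's own theorem, directly or by duality. For a generic bundle, $d/(\kappa-s)$ is the Sobolev exponent of $H^s$.

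If $V$ or $V^\perp$ is of gradient type, then $\dim\sum_\xi V(\xi)-\dim\bigcap_\xi V(\xi)=d$. This makes $\kappa$ easy to compute. For $d\ge3$ one finds the following values.

| Operator | $\kappa$ |
|---|---|
| $(-\Delta)^{s/2}$, or any admissible operator with $M=N$ | $0$ |
| $\nabla$ or $D^s$ on scalar functions | $1$ |
| $(\operatorname{div},\operatorname{curl})$ for $d=3$ | $1$ |
| $(\operatorname{div},\operatorname{curl})$ for $d\ge4$ | $d/2$ |
| $\nabla$ on vector fields, or $\nabla^k$ with $k\ge2$ | $d/2$ |
| The symmetric gradient, or its trace-free part | $d/2$ |

Individual entries are well known. Counterexamples for systems and higher order equations go back to De Giorgi [6] and Maz'ya [13], and for complex coefficients to Frehse [8]. Positive results for the curl in three dimensions are in [1, 12]. Camar-Eddine and Seppecher [3, 4] found a related dichotomy between the variational limits of diffusion and elasticity energies. The classical counterexamples exploit the rotational symmetry of a particular operator. We are not aware of an earlier construction for general symbols, or of a classification.

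### 1.2 The sharp exponent

Theorem 1.1 follows from a statement about bundles alone, which therefore also covers constant rank constraints such as incompressibility. Write $P$ also for the multiplier with symbol $P(\xi)$, and set

$$\mathcal V=PL^2(\mathbb R^d;\mathbb R^M),\qquad\mathcal V^\perp=(I-P)L^2(\mathbb R^d;\mathbb R^M).$$

**Theorem 1.2.** *Let $V$ be a bundle.*

*(a) Let $A$ be elliptic, $E\in\mathcal V$ and $G\in L^2\cap L^p$ with $2<p<\infty$. Suppose that $P(AE-G)$ is smooth in $\Omega$. Then, for some $\varepsilon=\varepsilon(V,\Lambda)>0$,*

$$\Big(r^{-d}\int_{B(x,r)}|E|^2\Big)^{1/2}\le Cr^{-a},\qquad a=\max\{\kappa-\varepsilon,\,d/p\},\tag{2}$$

*for $0<r\le1$, locally uniformly in $x\in\Omega$.*

*(b) Let $0<a<\kappa$. Let $E_0\in\mathcal V$ be smooth, with $E_0(x_0)\notin\bigcap_\xi V(\xi)$ for some $x_0\in\Omega$. Then there are a symmetric elliptic $A$, equal to $I$ outside a compact subset of $\Omega$, and $E\in\mathcal V$ with $P(AE)=E_0$, such that*

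$$\Big|\int E(x_n+\rho_nx)\,\zeta(x)\,dx\Big|\ge c\,\rho_n^{-a}\tag{3}$$

*for some $\zeta\in C_c^\infty$, $c>0$, $\rho_n\to0$ and $x_n\to x_\infty\in\Omega$.*

The substance of the paper is part (b) for generic bundles. We construct a thin oscillating beam, consisting of a field in $\mathcal V$ and a flux in $\mathcal V^\perp$, which carries energy from the unit scale to an arbitrarily small one. This requires that the beam can be focused, and that field and flux can be made to grow at the same rate. The first is possible for every nonconstant bundle. The second can fail only if $V$ or $V^\perp$ is of gradient type. We then turn the beam into a coefficient field which amplifies constant fields, and iterate.

Our argument uses the parity of the symbol, which excludes one-sided fractional derivatives.

**Open Problem 1.3.** What is the classification for symbols whose range is not invariant under complex conjugation?

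Section 2 contains notation and two tools. In Section 3 we prove Theorem 1.2(a), and part (b) in the gradient cases. Section 4 gives the algebraic characterization of the gradient, and Section 5 constructs the beams. In Section 6 we construct the singular solutions and deduce Theorem 1.1.

## 2 Preliminaries

We write $B_r=B(0,r)$ and $\langle\theta\rangle=1+|\theta|$. The multiplier with symbol $m$ is denoted $m(D)$. The class $\mathcal M_K$ consists of the measurable symmetric matrix fields with $K^{-1}I\le A\le KI$.

The operator $P$ is the sum of a constant matrix and a Calderón–Zygmund operator whose kernel $\mathcal K$ is homogeneous of degree $-d$. This kernel is real analytic away from the origin. Indeed, analyticity on the sphere means exponential decay of the spherical harmonic expansion, and passing from symbol to kernel changes its terms by factors of polynomial growth [20, Chapter III].

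We use the Hilbert space formulation customary in the theory of composites [15]. For $A\in\mathcal M_K$ and $f\in L^2$, the Lax–Milgram lemma gives a unique $\mathcal G_Af\in\mathcal V$ with $A\mathcal G_Af-f\in\mathcal V^\perp$. The operator $\mathcal G_A$ is symmetric, has norm at most $K$, and satisfies

$$\|A^{1/2}\mathcal G_Af\|_2\le\|A^{-1/2}f\|_2,\qquad\mathcal G_Af=P\big(f-(A-I)\mathcal G_Af\big).\tag{4}$$

The first tool recovers coefficients from a field and a flux, a device used by Souček [19].

**Lemma 2.1.** *Let $e,\sigma\in\mathbb R^M$.*

*(i) If $|e-\sigma|\le\frac{K-1}{K+1}|e+\sigma|$, there is a symmetric $A$ with $K^{-1}I\le A\le KI$ and $Ae=\sigma$.*

*(ii) For $0<\delta\le1$ there is a symmetric $A$ with $\delta I\le A\le\delta^{-1}I$ and*

$$Ae\cdot e+A^{-1}\sigma\cdot\sigma\le8|e\cdot\sigma|+6\delta(|e|^2+|\sigma|^2).$$

*Both choices can be made measurably.*

*Proof.* For (i), take a multiple $R$ of a reflection with $R(e+\sigma)=e-\sigma$ and $|R|\le\frac{K-1}{K+1}$, and put $A=(I-R)(I+R)^{-1}$.

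For (ii), we may change the sign of $\sigma$ so that $e\cdot\sigma\ge0$. Apply (i) with $K=1/\delta$ to $\tilde e=e+\delta\sigma$ and $\tilde\sigma=\sigma+\delta e$. Then $Ae\cdot e\le2\tilde e\cdot\tilde\sigma+2\delta|\sigma|^2$ and $A^{-1}\sigma\cdot\sigma\le2\tilde e\cdot\tilde\sigma+2\delta|e|^2$. Adding these gives the claim. ∎

The second tool is the standard expansion of a multiplier applied to an oscillating function.

**Lemma 2.2.** *Let $m$ be real, even, smooth and homogeneous of degree zero. Let $\phi$ be real and smooth near a compact set $F$, with $\nabla\phi\ne0$. Set $k=2d+4$ and*

$$L_mb=\sum_l(\partial_lm)(\nabla\phi)\,\partial_lb+\frac12\sum_{j,l}(\partial_j\partial_lm)(\nabla\phi)\,(\partial_j\partial_l\phi)\,b.$$

*Then, for smooth $b$ supported in $F$, $|\lambda|\ge1$ and all $x\in\mathbb R^d$,*

$$\Big|m(D)(be^{i\lambda\phi})-e^{i\lambda\phi}\Big(m(\nabla\phi)b+\frac1{i\lambda}L_mb\Big)\Big|\le C\lambda^{-2}\|b\|_{C^k}\langle x\rangle^{-d}.$$

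*Proof.* By conjugation we may take $\lambda>0$. At a fixed positive distance from $F$, use the kernel of $m(D)$ and integrate by parts twice. Near $F$, write

$$m(D)(be^{i\lambda\phi})(x)=\Big(\frac\lambda{2\pi}\Big)^d\iint e^{i\lambda((x-x')\cdot\xi+\phi(x'))}m(\xi)b(x')\,dx'\,d\xi.$$

Insert a cutoff in $C_c^\infty(\mathbb R^d\setminus\{0\})$ equal to one for $\xi$ near $\nabla\phi(F)$. The complementary part is handled by $d+2$ integrations by parts in $x'$. To the main part apply stationary phase [11, Theorem 7.7.5] at the nondegenerate critical point $x'=x$, $\xi=\nabla\phi(x)$. The first two terms are the ones displayed. ∎

## 3 Regularity

*Proof of Theorem 1.2(a).* Put $\sigma=AE-G$.

*Generic bundles.* We follow Meyers [14]. Let $\psi\in C_c^\infty(\Omega)$. The commutator $[P,\psi]$ has kernel bounded by $C\min\{|x-y|^{1-d},|x-y|^{-d}\}$, so it maps $L^2$ into $L^2\cap L^q$ for $q>2$ close to $2$. Choose $\tau>0$ with $\|I-\tau A\|_\infty<1$. If also $q\le p$, then

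$$\psi E-P\big((I-\tau A)\psi E\big)=-[P,\psi]E+\tau\big(\psi P\sigma+[P,\psi]\sigma+P(\psi G)\big)\in L^2\cap L^q.$$

The norm of $P$ on $L^q$ tends to one as $q\to2$. A Neumann series therefore gives $\psi E\in L^q$ for $q=\min\{p,q_0\}$, where $q_0=q_0(V,\Lambda)>2$. Hölder's inequality gives (2).

*Constant bundles and bundles of gradient type.* Put $G'=G+P\sigma\in L^p_{loc}(\Omega)$, so that $\sigma':=AE-G'\in\mathcal V^\perp$. If $V$ is constant, then $\sigma'\cdot E=0$ pointwise. Hence $|E|\le\Lambda|G'|$, and (2) follows.

If $V$ is of gradient type, use the indices $0$ and $1$ for components in $V_0$ and in the range of $J$. Then $E=E^0+J\nabla v$ with $v\in H^1_{loc}$, while $(\sigma')^0=0$ and $\operatorname{div}J^T\sigma'=0$. Therefore

$$E^0=A_{00}^{-1}\big((G')^0-A_{01}J\nabla v\big),\qquad\operatorname{div}\big(J^T(A_{11}-A_{10}A_{00}^{-1}A_{01})J\nabla v\big)=\operatorname{div}G''$$

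with $G''\in L^p_{loc}(\Omega)$. The Schur complement of an elliptic matrix is elliptic, so this is a scalar elliptic equation. Compare $v$ with the solution of the homogeneous equation having the same boundary values on $B(x,R)$. The De Giorgi–Nash theorem and Caccioppoli's inequality give, for some $\varepsilon>0$,

$$\int_{B(x,r)}|\nabla v|^2\le C\Big(\frac rR\Big)^{d-2+4\varepsilon}\int_{B(x,R)}|\nabla v|^2+CR^{d-2d/p}.$$

The usual iteration [9, Chapter III, Lemma 2.1] yields (2).

If $V^\perp$ is of gradient type, note that $A^{-1}\sigma'+A^{-1}G'=E\in\mathcal V$. The preceding argument applies to $\sigma'$, with bundle $V^\perp$ and coefficient $A^{-1}$. It gives (2) for $\sigma'$ and hence for $E$. ∎

*Proof of Theorem 1.2(b) when $V$ or $V^\perp$ is of gradient type.* We use the examples of [14], matched to a constant field. After a linear change of variables in $x$, the map $J$ is an isometry. The hypothesis says that $E_0(x_0)=Jg+z'$ with $g\ne0$ and $z'$ orthogonal to the range of $J$. Let $g_r(x)$ and $g_t(x)$ be the parts of $g$ parallel and orthogonal to $x$. Define

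$$X=|x|^{-a}\big((1-a)g_r+g_t\big),\qquad Y=|x|^{-a}\Big(g_r+\frac{d-1-a}{d-1}g_t\Big)\qquad\text{in }B_1,$$

and $X=Y=g$ elsewhere. Then $X-g$ is the gradient of $(g\cdot x)(|x|^{-a}-1)_+$, and $Y-g$ is divergence free in $\mathbb R^d$. Since $a<1$, both are in $L^2$, and $X\cdot Y\ge c(1+|X|^2+|Y|^2)$.

If $V$ is of gradient type, set

$$E=E_0+J(X-g)\Big(\frac{x-x_0}\rho\Big),\qquad\sigma=E_0+J(Y-g)\Big(\frac{x-x_0}\rho\Big).$$

If $V^\perp$ is of gradient type, exchange $X$ and $Y$. In either case $E\in\mathcal V$ and $P\sigma=E_0$. For small $\rho$ we have $\sigma\cdot E\ge c(|E|^2+|\sigma|^2)$ in $B(x_0,\rho)$, and $\sigma=E$ outside this ball. Lemma 2.1(i) provides $A$ with $AE=\sigma$. The mean of $X$ or $Y$ over a sphere of radius $r<1$ is a positive multiple of $r^{-a}g$, so (3) holds with $x_n=x_0$ and a radial bump function $\zeta$. ∎

## 4 A Characterization of the Gradient

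Let $V$ be a nonconstant bundle of rank $N$. In suitable orthonormal coordinates on $\mathbb R^M$, and for $\xi$ in an open convex cone $\Gamma$,

$$V(\xi)=\{(y,T(\xi)y):y\in\mathbb R^N\},\qquad V(\xi)^\perp=\{(-T(\xi)^Tz,z):z\in\mathbb R^{M-N}\}.$$

Here $T$ is analytic, homogeneous of degree zero, and nonconstant. Define

$$\Pi(\xi,y,z)=\nabla_\xi\big(z\cdot T(\xi)y\big),\qquad Q(\xi,y,z)=\nabla^2_\xi\big(z\cdot T(\xi)y\big).$$

Euler's relation gives

$$\xi\cdot\Pi=0,\qquad Q\xi=-\Pi.\tag{5}$$

We consider only triples $(\xi,y,z)$ with $\Pi\ne0$. At such a triple, let $\pi$ be the orthogonal projection onto the $(d-2)$-dimensional space $U=\{\xi,\Pi\}^\perp$, and put

$$W_0=\pi QU,\qquad W_1=\pi\,\Pi(\xi,\mathbb R^N,z),\qquad W_2=\pi\,\Pi(\xi,y,\mathbb R^{M-N}).$$

The vector $\Pi$ will be the direction of the beam. The spaces $W_i$ record how it can be steered by changing the frequency, the field or the flux.

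The proof of the first lemma is modeled on the classical fact that the fibers of a degenerate Gauss map are linear [10].

**Lemma 4.1.** *On a nonempty open set of triples, $W_0+W_1+W_2=U$.*

*Proof.* Work where some component $\Pi_j$ is nonzero, and put $\hat\Pi=\Pi/\Pi_j$. The differential of

$$\Psi(\xi,y,z)=(y,\,z,\,Ty,\,T^Tz,\,\hat\Pi)$$

has kernel $L\times\{0\}\times\{0\}$, where

$$L=\{n\in\mathbb R^d:\ (\partial_nT)y=0,\ (\partial_nT)^Tz=0,\ Qn\in\mathbb R\Pi\}.$$

We have $\xi\in L\subset\Pi^\perp$. By (5), a vector of $U$ orthogonal to all three $W_i$ belongs to $L$. It therefore suffices to show that $\dim L=1$ on an open set.

Restrict to an open set on which $\Psi$ has constant rank and is a submersion onto a manifold $\Sigma$. Denote the coordinates of the target by $(y,z,y',z',\hat\Pi)$, and consider the one-form $\Theta=z\cdot dy'-z'\cdot dy$ on $\Sigma$. Its pullback is $\Pi\cdot d\xi\ne0$.

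Fix a point of $\Sigma$. Let $L'$ be the space of $n\perp\hat\Pi$ for which the covector $n\cdot d\hat\Pi$ on $\Sigma$ is a multiple of $\Theta$. Write this multiple as $-\ell(n)\Theta$, so that $\ell$ is linear on $L'$. At any point of the fiber, and for $n\perp\Pi$,

$$\Pi_j\,\Psi^*(n\cdot d\hat\Pi)=Qn\cdot d\xi+z\cdot(\partial_nT)\,dy+dz\cdot(\partial_nT)y.$$

Pullback by a submersion is injective on covectors. Hence $L=L'$ at every point of the fiber, and taking $n=\xi$ gives $\ell(\xi)\Pi_j=1$. The fiber has dimension $\dim L'$, the vectors $y,z$ are constant on it, and $\xi\in L'$. Thus $\xi$ ranges over an open subset of $L'$.

Consider the fixed vectors $e=(y,y')$ and $f=(-z',z)$. Differentiating $P(\xi)(y,T(\xi)y)=(y,T(\xi)y)$ and pairing with $f$ shows that $\Pi_j=f\cdot(\partial_jP)e$ on the fiber. So

$$\ell(\xi)\,f\cdot\partial_jP(\xi)e=1$$

on an open subset of $L'$. If $\dim L'\ge2$, analyticity extends this identity to the connected set $L'\setminus\{0\}$, which contains a zero of $\ell$. This is impossible. ∎

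**Lemma 4.2.** *Let $d\ge3$. If $W_0=W_1=0$ and $W_2=U$ on a nonempty open set of triples, then $V$ is of gradient type. If $W_0=W_2=0$ and $W_1=U$ on such a set, then $V^\perp$ is of gradient type.*

*Proof.* The two statements are exchanged by replacing $T$ with $-T^T$, so we prove the first. Fix $y_0$, a small ball of $\xi$'s and an open set $Z$ of $z$'s for which the hypothesis holds. Restrict $\xi$ to an affine hyperplane through the center of this ball which misses the origin, and put $F=Ty_0$. Since $W_2=U$, the vectors $\Pi(\xi,y_0,z)$ span $\xi^\perp$. Hence $F$ is an immersion in $d-1\ge2$ variables.

By (5), the condition $W_0=0$ means that $Qn\cdot n=0$ for all $n\perp\Pi$. Thus, for $z\in Z$,

$$z\cdot\partial_nF=0\quad\Longrightarrow\quad z\cdot\partial_n^2F=0.$$

The hyperplane $(\partial_nF)^\perp$ meets $Z$ for a nonempty open set of directions $n$. For these, $\partial_n^2F\wedge\partial_nF=0$. This identity is polynomial in $n$, so it holds for all $n$.

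We now recall the usual proof that such a map is projective. A quadratic map which sends each $n$ to a multiple of $n$ is the product of $n$ and a linear form. Hence

$$F_{ij}=\lambda_iF_j+\lambda_jF_i$$

for smooth functions $\lambda_i$. Put $R_{ij}=\partial_j\lambda_i-\lambda_i\lambda_j$. For $i\ne j$, the equality $\partial_jF_{ii}=\partial_iF_{ij}$ reads

$$(2R_{ij}-R_{ji})F_i-R_{ii}F_j=0.$$

It follows that $R=0$. So $\lambda_i=-\partial_i\log\ell$ for a positive function $\ell$, and the second derivatives of both $\ell$ and $\ell F$ vanish. By homogeneity,

$$T(\xi)y_0=J_0\xi/\ell(\xi)$$

on an open set, with $\ell$ and $J_0$ linear. The pair $(\ell,J_0)$ is injective because $F$ is an immersion.

Next, $W_1=0$ gives $d(z\cdot Ty)\wedge d(z\cdot F)=0$ for all $y$ and all $z\in Z$, and hence for all $z$. If two linear maps satisfy $a(z)\wedge b(z)=0$ and $b$ has rank at least two, then $a$ is a multiple of $b$. Indeed, polarization shows that $a$ vanishes on $\ker b$, and the induced map on the range of $b$ preserves every line.

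Thus $d(Ty)=c\,dF$ for a scalar function $c$. Differentiation gives $(\partial_ic)F_j=(\partial_jc)F_i$, so $c=c(y)$ is constant in $\xi$. It is linear in $y$, and $c(y_0)=1$.

Consequently $V_0=\{(y,T(\xi)y):c(y)=0\}$ is a fixed space of dimension $N-1$. The linear map $J\xi=(\ell(\xi)y_0,J_0\xi)$ satisfies $J\xi\notin V_0$ for every $\xi\ne0$. The inclusion $V_0+\mathbb RJ\xi\subset V(\xi)$ holds on an open set, hence everywhere by analyticity, and the dimensions agree. Finally, replace $J$ by its projection onto $V_0^\perp$. ∎

**Proposition 4.3.** *Let $V$ be generic. There is a triple at which, for every $\nu\in\mathbb R$, one can find a symmetric $S:U\to U$ and linear maps $X_i:U\to W_i$, $i=1,2$, such that*

$$\pi QS+X_1+X_2-\nu I\ \text{ is nilpotent},\qquad\operatorname{tr}X_1=\operatorname{tr}X_2.$$

*Proof.* The open set of Lemma 4.1 contains a triple at which either $W_1=W_2=0$, or at least two of the $W_i$ are nonzero. Otherwise, since nonvanishing of each $W_i$ is an open condition, Lemma 4.2 would apply. Fix such a triple, and let $\bar Q=\pi Q|_U$.

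The symmetric map $\bar Q$ is injective on the orthogonal complement $W'$ of $W_1+W_2$ in $U$. Define $S\bar Qn=\nu n$ for $n\in W'$. The form $S\bar Qn\cdot\bar Qn'=\nu\,n\cdot\bar Qn'$ is symmetric, so $S$ extends to a symmetric map of $U$. The transpose of $\nu I-\bar QS$ vanishes on $W'$. Therefore $\nu I-\bar QS=X_1+X_2$ for some $X_i:U\to W_i$. If $W_1=W_2=0$, we are done.

Otherwise choose $n\in U$ such that $\bar Qn\cdot n\ne0$ if $W_0\ne0$, and $n\not\perp W_i$ if $W_i\ne0$ for $i=1,2$. Add $c\,n\otimes n$ to $S$ and $v_i\otimes n$ to $X_i$, where $v_i\in W_i$. The sum $\bar QS+X_1+X_2$ changes by

$$(c\bar Qn+v_1+v_2)\otimes n,$$

which is nilpotent if its trace vanishes. At least two of the numbers $c\,\bar Qn\cdot n$, $v_1\cdot n$, $v_2\cdot n$ can be prescribed freely. We can therefore make their sum zero while giving $v_1\cdot n-v_2\cdot n$ the value which equalizes the traces. ∎

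## 5 Concentration of Energy

**Proposition 5.1.** *Let $V$ be generic and $0<\eta<1/80$. There is $C$ such that, for a sequence $r\to0$, there are $e\in\mathcal V$ and $\sigma\in\mathcal V^\perp$ with*

$$|e|+|\sigma|\le C(r+|x|)^{-d/2-\eta},\qquad\int_{B_r}e\cdot\sigma\ge1,\qquad\int_{B_1\setminus B_r}|e\cdot\sigma|\le\frac1{32}.\tag{6}$$

*Proof.* With $k$ as in Lemma 2.2, set

$$\mu=\frac\eta2,\qquad\gamma=\frac\mu{4k+d},\qquad b=\frac d2+\mu+\frac{(d-2)\gamma}2\le\frac d2+\eta.$$

Let $(\xi_0,y_0,z_0)$ be the triple of Proposition 4.3. After scaling $y_0$ and rotating $\mathbb R^d$, we may assume that $\Pi(\xi_0,y_0,z_0)$ is the first coordinate vector $\mathbf e_1$. Apply the proposition with $\nu=1+\gamma$. The map $H=\pi QS+X_1+X_2-I$ of $U$ is then $\gamma I$ plus a nilpotent map, so

$$|t^H|\le Ct^{3\gamma/4},\qquad|t^{-H}|\le Ct^{-5\gamma/4}\qquad(0<t\le1).\tag{7}$$

When $d=2$ we have $U=0$, and the variable $v$ below is absent.

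*Step 1: phase and amplitude.* Write $x=t(\mathbf e_1+\omega)$ with $t>0$ and $\omega\perp\mathbf e_1$ small. Choose linear maps $Y,Z$ on $U$ with $\pi\Pi(\xi_0,Yv,z_0)=X_1v$ and $\pi\Pi(\xi_0,y_0,Zv)=X_2v$. Define

$$\phi=t^{-\mu}\Big(\xi_0\cdot\omega+\tfrac12S\pi\omega\cdot\pi\omega\Big),\qquad y=y_0+Y\pi\omega,\qquad z=z_0+Z\pi\omega.$$

At $\mathbf e_1$ we have $\nabla\phi=\xi_0$ and

$$\nabla^2\phi=-(1+\mu)(\xi_0\otimes\mathbf e_1+\mathbf e_1\otimes\xi_0)+S\pi.$$

The vector field $\mathbf p=\Pi(\nabla\phi,y,z)$ is homogeneous of degree $1+\mu$. It satisfies $\mathbf p(\mathbf e_1)=\mathbf e_1$ and $\pi\,\partial_v\mathbf p(\mathbf e_1)=(I+H)v$ for $v\in U$. Moreover $\operatorname{div}\mathbf p=\tau_0+\tau_1+\tau_2$, where

$$\tau_0=\operatorname{tr}(Q\nabla^2\phi),\qquad\tau_1=\sum_lz\cdot(\partial_lT)\,\partial_ly,\qquad\tau_2=\sum_l\partial_lz\cdot(\partial_lT)\,y,$$

and the symbols are evaluated at $\nabla\phi$. At $\mathbf e_1$, (5) gives $\tau_0=2(1+\mu)+\operatorname{tr}\pi QS$, while $\tau_i=\operatorname{tr}X_i$ for $i=1,2$. Consequently

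$$\operatorname{div}\mathbf p=t^\mu\big(2b+O(|\omega|)\big),\qquad\tau_1-\tau_2=O(t^\mu|\omega|).\tag{8}$$

For small $\omega$ we use the coordinates $t$, $\theta=\phi$ and $v=t^{-H}\pi\omega$. In these,

$$dx=j(\omega)\,t^{2b-\mu}\,\frac{dt}t\,d\theta\,dv,\tag{9}$$

with $j$ smooth and positive. Let $\psi$ be a bump function supported in $\{|v|\le1\}$. Let $\psi_1$ be a cutoff with small support, equal to one near $\omega=0$. Put

$$c=t^{-b}\psi(v)\psi_1(\omega).$$

On the support of $c$, for $t\le1$, (7) gives $|\omega|\le C\langle\theta\rangle t^{3\gamma/4}$. Also $|\omega-\pi\omega|\le C(t^\mu|\theta|+|\omega|^2)$. Hence the derivative $\mathcal X=t^{-\mu}\mathbf p\cdot\nabla$ satisfies

$$\mathcal Xt=t\big(1+O(|\omega|)\big),\qquad\mathcal X\omega=O(|\omega|),\qquad\mathcal X(\pi\omega)=H\pi\omega+O(\langle\theta\rangle^2t^{3\gamma/2}).$$

By (7), $\mathcal Xv=O(\langle\theta\rangle^2t^{\gamma/4})$. Together with (8), this gives

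$$|\operatorname{div}(c^2\mathbf p)|+c^2|\tau_1-\tau_2|\le C\langle\theta\rangle^2\,t^{\mu-2b+\gamma/4}.\tag{10}$$

*Step 2: the fields.* Choose a nonzero real Schwartz function $\alpha$ with Fourier support in $\{1\le|\lambda|\le2\}$, and put $\beta=-\alpha'$. Then $w=\frac12(\alpha\beta'-\alpha'\beta)$ satisfies $\int w=\int(\alpha')^2>0$.

Let $\sum_\rho\vartheta_0(t/\rho)=1$ be a dyadic partition of unity, with $\vartheta_0$ supported in $[1/2,2]$. For dyadic numbers $\rho_0\le t_0/4$ and $t_0\le1/2$, put

$$\vartheta(t)=\sum_{\rho_0\le\rho\le t_0}\vartheta_0(t/\rho),\qquad\mathbf y=\alpha'(\phi)\,\vartheta c\,y,\qquad\mathbf z=\beta'(\phi)\,\vartheta c\,z.$$

Thus $\vartheta=1$ on $[\rho_0,t_0]$. Until the last paragraph of the proof, constants do not depend on $\rho_0$ or $t_0$.

Let $\chi$ be smooth, even, homogeneous of degree zero and supported in $\Gamma\cup(-\Gamma)$, with $\chi=1$ near the values of $\nabla\phi$ on the support of $c$. Define

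$$e=\big(\chi(D)\mathbf y,\ (\chi T)(D)\mathbf y\big)\in\mathcal V,\qquad\sigma=\big(-(\chi T^T)(D)\mathbf z,\ \chi(D)\mathbf z\big)\in\mathcal V^\perp.$$

Rescale each dyadic piece to unit size, expand $\alpha$ and $\beta$ in Fourier integrals, and apply Lemma 2.2. We obtain $e=e^\flat+R$ and $\sigma=\sigma^\flat+R'$, where

$$e^\flat=\big(\mathbf y,\ T\mathbf y+\alpha(\phi)L_T(\vartheta cy)\big),\qquad\sigma^\flat=\big(-T^T\mathbf z-\beta(\phi)L_{T^T}(\vartheta cz),\ \mathbf z\big).$$

The piece at scale $\rho$ has frequency comparable to $\rho^{-\mu}$, and its rescaled amplitude has $C^k$ norm at most $C\rho^{-b-2k\gamma}$. By the choice of $\gamma$,

$$|R|+|R'|\le C\sum_{\rho_0\le\rho\le t_0}\rho^{(\mu-d)/2}\langle x/\rho\rangle^{-d}.\tag{11}$$

In particular, the remainders are bounded by $C|x|^{(\mu-d)/2}$ and have $L^2$ norm at most $Ct_0^{\mu/2}$. The main terms are supported in the support of $\vartheta c$, and are bounded there by $Ct^{-b}\langle\theta\rangle^{-2}$. These bounds and (9) give

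$$\|e\cdot\sigma-e^\flat\cdot\sigma^\flat\|_1\le Ct_0^{\mu/2},\qquad|e|+|\sigma|\le C(\rho_0+|x|)^{-d/2-\eta}.\tag{12}$$

*Step 3: the product.* For any scalar function $f$,

$$z\cdot L_T(fy)=\mathbf p\cdot\nabla f+(\tau_1+\tfrac12\tau_0)f,\qquad y\cdot L_{T^T}(fz)=\mathbf p\cdot\nabla f+(\tau_2+\tfrac12\tau_0)f.$$

Therefore

$$e^\flat\cdot\sigma^\flat=w(\theta)\operatorname{div}(\vartheta^2c^2\mathbf p)+\tfrac12(\alpha\beta)'(\theta)\,(\tau_1-\tau_2)\,\vartheta^2c^2.$$

By (9), (10) and (12), the function $\mathfrak m=w(\theta)c^2\,\mathbf p\cdot\nabla(\vartheta^2)$ satisfies

$$\|e\cdot\sigma-\mathfrak m\|_1\le Ct_0^{\gamma/4}.$$

Since $t\le|x|\le2t$ on the support of $c$, the function $\mathfrak m$ vanishes for $2\rho_0<|x|<t_0$. By (9) and dominated convergence,

$$\int_{B_{2\rho_0}}\mathfrak m\ \longrightarrow\ c_0:=j(0)\int w\,d\theta\int\psi^2\,dv>0\qquad\text{as }\rho_0\to0.$$

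Fix $t_0$ so small that $Ct_0^{\gamma/4}\le c_0/64$. For all small $\rho_0$ we then have

$$\int_{B_{2\rho_0}}e\cdot\sigma\ge\frac{c_0}2,\qquad\int_{B_{t_0}\setminus B_{2\rho_0}}|e\cdot\sigma|\le\frac{c_0}{64}.$$

Dilating by $t_0$ and multiplying the fields by a constant gives (6), with $r=2\rho_0/t_0$. ∎

## 6 Singular Solutions

The beam does not solve an equation. We first use it to build coefficients which concentrate an exact solution.

**Proposition 6.1.** *Let $V$ be generic and $0<\eta<1/80$. There are arbitrarily small $r$ such that, with $K=r^{-4\eta}$, the following holds. For each unit vector $z\in\mathbb R^M$ there are $\tilde A\in\mathcal M_K$, equal to $I$ on $B_r$ and outside $B_1$, and $W\in\mathcal V$, such that*

$$\tilde A(z+W)-z\in\mathcal V^\perp,\qquad\int_{B_r}|z+W|\ge\frac{r^{d/2}}K.\tag{13}$$

*Proof.* All constants in this proof are independent of $r$ and $z$. Take $e,\sigma$ from Proposition 5.1. On $B_1\setminus B_r$ define $A$ by Lemma 2.1(ii) with $\delta=c|x|^{3\eta}$, and set $A=I$ elsewhere. If $c$ is small, (6) gives

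$$\int_{B_1\setminus B_r}Ae\cdot e+A^{-1}\sigma\cdot\sigma\le\frac12,\qquad\int_{B_1}|A|+|A^{-1}|\le C.\tag{14}$$

Write $\mathcal G=\mathcal G_A$, and put $h=(e+\sigma)\mathbf 1_{B_r}$ and $F_r=\mathcal Gh$.

*Step 1: the source $h$ is felt outside $B_1$.* Since $\mathcal G(Ae+\sigma)=e$, we have $e-F_r=\mathcal G((Ae+\sigma)\mathbf 1_{B_r^c})$. By (4), (6) and (14),

$$\|A^{1/2}F_r\|_{L^2(B_r^c)}\le C.\tag{15}$$

The fields $F_r-e\in\mathcal V$ and $AF_r-h+\sigma\in\mathcal V^\perp$ are orthogonal, and they coincide on $B_r$. Hence

$$0\ge\int_{B_r^c}(F_r-e)\cdot(AF_r+\sigma)=\int_{B_r^c}\big(AF_r\cdot F_r-F_r\cdot(Ae-\sigma)\big)+\int_{B_r}e\cdot\sigma,$$

where we used $\int_{\mathbb R^d}e\cdot\sigma=0$. On $B_1\setminus B_r$, the first integrand on the right is at least $-\frac12(Ae\cdot e+A^{-1}\sigma\cdot\sigma)$. Thus $\int_{B_1^c}F_r\cdot(e-\sigma)\ge3/4$, and so

$$\int_{B_1^c}|F_r|\,|x|^{-d/2-\eta}\,dx\ge c.\tag{16}$$

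*Step 2: it is felt arbitrarily far away.* By (4), $F_r=Pq_r$ with $q_r=h-(A-I)F_r$. The functions $q_r$ are supported in $\overline{B_1}$, and are bounded in $L^1$ by (6), (14) and (15). Along a subsequence they converge weakly to a measure $q$. Then $F_r\to F=\mathcal K*q$ locally uniformly in $\{|x|>1\}$.

By (15), $|F_r|\to|F|$ weakly in $L^2(B_1^c)$. Hence (16) shows that $F\not\equiv0$. Being analytic in the connected set $\{|x|>1\}$, the function $F$ does not vanish identically on any open subset of it.

*Step 3: coupling to a constant field.* Let $W_z=-\mathcal G((A-I)z)$, so that $A(z+W_z)-z\in\mathcal V^\perp$. By (4) and (14), $\|A^{1/2}W_z\|_2\le C$. Therefore $(A-I)(z+W_z)$ is bounded in $L^1$ and supported in $\overline{B_1}$. Since

$$W_z=-P\big((A-I)(z+W_z)\big),$$

there is $R_0\ge2$ such that $|W_z|\le1/4$ for $|x|\ge R_0$.

By Step 2, we can fix $f\in C_c^\infty(\{|x|>R_0\};\mathbb R^M)$ with $\int f\cdot F=1$. In the same way, (4) and (14) show that $\mathcal Gf$ is bounded on the support of $f$, uniformly in $r$. Fix $\tau>0$ such that $\tau|f|$ and $\tau|\mathcal Gf|$ are at most $1/4$ there, and set

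$$W=W_z\pm\tau\mathcal Gf.$$

By symmetry, $\int h\cdot\mathcal Gf=\int F_r\cdot f\to1$. So, for small $r$, one choice of sign gives $|\int h\cdot(z+W)|\ge\tau/2$. By (6),

$$\int_{B_r}|z+W|\ge c\,r^{d/2+\eta}.$$

On the support of $f$ we have $|z+W|\ge1/2$. There, Lemma 2.1(i) with $K=2$ gives $\tilde A$ with $\tilde A(z+W)=z+W\mp\tau f$. Put $\tilde A=A$ elsewhere. Then $\tilde A(z+W)-z\in\mathcal V^\perp$, and $\tilde A\in\mathcal M_{Cr^{-3\eta}}$.

A fixed dilation brings the support of $f$ into $B_1$. For small $r$, all constants are absorbed by $K=r^{-4\eta}$. ∎

*Proof of Theorem 1.2(b) for generic $V$.* Choose $0<\eta<1/80$ so small that

$$a\le\frac{d/2-40\eta}{1+40(d+3)\eta}.\tag{17}$$

Take $r$ and $K$ from Proposition 6.1, and put $\delta=K^{-10}=r^{40\eta}$, so that $r\le\delta^2$. Constants in the induction below depend only on $V$. We take $r$ so small that $K$ is large compared with them.

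We construct $A_n\in\mathcal M_K$, fields $E_n=\mathcal G_{A_n}E_0$, vectors $z_n\ne0$ and nested balls $B(x_n,\rho_n)$ such that

$$A_n=I\quad\text{and}\quad|E_n-z_n|\le\delta|z_n|\qquad\text{on }B(x_n,\rho_n).\tag{18}$$

Start with $A_0=I$, $z_0=E_0(x_0)$ and a small ball with closure in $\Omega$.

For the inductive step, translate, dilate and multiply by a constant so that $x_n=0$, $\rho_n=1/\delta$ and $|z_n|=1$. Take $\tilde A$ and $W$ from Proposition 6.1 with $z=z_n$. Let $A_{n+1}=\tilde A$ on $B_1$ and $A_{n+1}=A_n$ elsewhere. By (4) and (13),

$$\|W\|_2\le CK,\qquad|W(x)|\le CK^2|x|^{-d}\quad\text{for }|x|\ge2.$$

Moreover,

$$E_n+W-E_{n+1}=\mathcal G_{A_{n+1}}\big((\tilde A-I)(E_n-z_n)+(A_n-I)W\big).$$

By (18), the function in parentheses has $L^2$ norm at most $CK\delta+CK^3\delta^{d/2}$. Hence $\Delta=E_{n+1}-E_n$ satisfies

$$\|\Delta-W\|_2\le CK^4\delta,\qquad\|\Delta\|_2\le CK.$$

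It follows from (13) that $\int_{B_r}|\Delta|\ge r^{d/2}/(2K)$. The shell $B_r\setminus B_{(1-2\delta)r}$ contributes at most $CK\delta^{1/2}r^{d/2}$ to this integral.

Next, $\Delta=-Pg$ with $g=(A_{n+1}-I)\Delta+(\tilde A-I)E_n$. Here $g=0$ on $B_r$ and $\|g\|_2\le CK^2$. Thus $\Delta$ is smooth in $B_r$, and

$$|\nabla\Delta|\le CK^2(\delta r)^{-d/2-1}\qquad\text{on }B_{(1-\delta)r}.$$

Choose $x_{n+1}\in B_{(1-2\delta)r}$ such that $z_{n+1}:=\Delta(x_{n+1})$ satisfies $|z_{n+1}|\ge cr^{-d/2}/K$. Put $\rho_{n+1}=\delta^{d+2}r$. On $B(x_{n+1},\rho_{n+1})$ we have

$$|E_{n+1}-z_{n+1}|\le2+CK^2\delta^{d/2+1}r^{-d/2}\le CK^3\delta^2|z_{n+1}|\le\delta|z_{n+1}|.$$

This proves (18) for $n+1$. On the same ball $|\Delta|\ge|z_{n+1}|/2$.

Undo the normalization, and write $m_n=|z_n|\rho_n^{d/2}$. We have shown that

$$\rho_{n+1}=\delta^{d+3}r\,\rho_n,\qquad|z_{n+1}|\ge\delta r^{-d/2}|z_n|,\qquad m_{n+1}\le C\|E_{n+1}-E_n\|_2\le CK\delta\,m_n.$$

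By the first two relations and (17), $|z_n|\ge c\rho_n^{-a}$. By the third, $E_n$ converges in $L^2$ to some $E\in\mathcal V$, with $\|E-E_n\|_2\le CK\delta\,m_n$.

The balls shrink to a point $x_\infty\in\Omega$, and at every other point the sequence $A_n$ is eventually constant. Its limit $A\in\mathcal M_K$ satisfies $P(AE)=E_0$. Finally, for a fixed $\zeta\in C_c^\infty(B_1)$ with integral one,

$$\Big|\int E(x_n+\rho_nx)\zeta(x)\,dx-z_n\Big|\le CK\delta|z_n|\le\tfrac12|z_n|.$$

This gives (3). ∎

*Proof of Theorem 1.1.* Let $m=\mathcal D(\mathcal D^*\mathcal D)^{-1}$. This symbol is homogeneous of degree $-s$, and $P=m\mathcal D^*=\mathcal Dm^*$. Statement 1 clearly implies statement 2.

Suppose that $s\ge\kappa$. If $s>d/2$, statement 1 is Sobolev's embedding. Otherwise we may assume $2<p<\infty$. Let $u$ solve (1), and put $E=\mathcal Du\in\mathcal V$. The distribution $\mathcal D^*(AE-G)$ vanishes in $\Omega$. By pseudolocality, the high frequency part of $P(AE-G)$ is smooth in $\Omega$, and its low frequency part is smooth everywhere. Hence (2) holds with $0<a<s$.

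The Littlewood–Paley piece $u_j$ of $u=m^*(D)E$ is $2^{-js}$ times the convolution of $E$ with an $L^1$-normalized Schwartz kernel at scale $2^{-j}$. By (2),

$$|u_j|+2^{-j}|\nabla u_j|\le C2^{-j(s-a)}\qquad(j\ge0),$$

locally uniformly in $\Omega$. Thus $u$ is locally Hölder continuous.

It remains to prove the last assertion, which also shows that statement 2 implies statement 3. Let $s<\kappa$ and $q>d/(\kappa-s)$, and choose $a$ with $s+d/q<a<\kappa$.

Let $\pi_0$ be the orthogonal projection onto the complement of $\bigcap_\xi V(\xi)$. Since $V$ is not constant, $\pi_0m\not\equiv0$. If both $\xi_1^d\pi_0m$ and $\xi_2^d\pi_0m$ were polynomials, then $\pi_0m$ would be a polynomial, although its degree is negative. So for some $j\in\{1,2\}$ the kernel of $\xi_j^d\pi_0m$ is nonzero at a point $x_0\ne0$. We can therefore choose $\psi\in C_c^\infty(\mathbb R^d;\mathbb R^N)$, supported near the origin, such that the smooth field

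$$E_0=m(D)\partial_j^d\psi\in\mathcal V$$

has $\pi_0E_0(x_0)\ne0$. Let $\Omega$ be a ball about $x_0$ disjoint from the support of $\psi$, and take $A$ and $E$ from Theorem 1.2(b).

We have $E=E_0-P((A-I)E)$ with $(A-I)E\in L^1$, so $\hat E$ is bounded. Since $s<d/2$, the function $u=m^*(D)E$ belongs to $H^s$, and $\mathcal Du=E$. For $\varphi\in C_c^\infty(\Omega;\mathbb R^N)$,

$$\int A\mathcal Du\cdot\mathcal D\varphi=\int E_0\cdot\mathcal D\varphi=\int\partial_j^d\psi\cdot\varphi=0.$$

Suppose that $u\in L^q_{loc}(\Omega)$. For a unit vector $z$ we have $|\mathcal D^*(\zeta z)|\le C\langle x\rangle^{-d-s}$. Using the $L^q$ bound near $x_\infty$ and the $L^2$ bound elsewhere, we find

$$\Big|\int E(x_n+\rho_nx)\cdot z\,\zeta(x)\,dx\Big|=\rho_n^{-s}\Big|\int u(x_n+\rho_nx)\cdot\mathcal D^*(\zeta z)(x)\,dx\Big|\le C\rho_n^{-s-d/q}.$$

This contradicts (3). ∎
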